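\documentclass[oneside,reqno,11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bL}{\mathbb{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Fuk}{Fuk}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\rk}{rk}
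\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{A global Maurer-Cartan chart for closed symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed symplectic manifold contains an immersed Lagrangian $\bL$, a finite union of small tori, whose Maurer-Cartan dga is a global mirror. The localized mirror functor of $\bL$ identifies the split-closed Fukaya category with the split-closed category of matrix factorizations over this dga, and every Lagrangian brane is a direct summand of a finite rank Maurer-Cartan deformation of $\bL$. The rank is at most linear in the volume of the brane. Hence branes of bounded volume occur in a single affinoid family, and only finitely many of them are rigid.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed Lagrangian $L$ is deformed in Floer theory by solving the weak Maurer-Cartan equation
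\begin{equation}\label{eqn:mc}
m_0(1)+m_1(b)+m_2(b,b)+\cdots=\lambda\cdot\one
\end{equation}
of Fukaya-Oh-Ohta-Ono \cite{FOOO}. The coefficients of this equation define a noncommutative curved dga $(\cA_L,d,W)$. Cho, Hong and Lau \cite{CHL} constructed a functor from the Fukaya category to matrix factorizations over it, and proposed this functor as a uniform source of homological mirror symmetry.

In general the functor sees only part of the mirror. Hong \cite{Ho} identified $\cA_L$ with the Koszul dual of $CF(L,L)$, and used a dual noncompact Lagrangian to locate the Maurer-Cartan space of $L$ as a chart in a given mirror space. In his examples immersed Lagrangians have larger charts than embedded ones, and he notes that a single Lagrangian sometimes produces the whole mirror. For a class of unobstructed graded immersions, Hong, Lau and Tan \cite{HLT} describe the functor completely on the subcategory generated by $L$. This leaves the question of which symplectic manifolds have a Lagrangian whose chart is the whole mirror.

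We show that all closed symplectic manifolds do, if the Lagrangian is allowed to be obstructed. Let $\bL=\bigcup L_i$ be a transverse union of Lagrangians. A \emph{finite rank deformation} $(\bL\otimes V,b)$ consists of finite dimensional $\Z/2$-graded vector spaces $V_i$ and an odd solution
$$b\in\bigoplus_{i,j}\mathrm{Hom}(V_i,V_j)\otimes CF(L_i,L_j;\Lambda_+)$$
of \eqref{eqn:mc}. We write $\Fuk_\lambda(M)$ for the $\Z/2$-graded Fukaya category over $\Lambda$ formed by these deformations together with an arbitrary finite collection of weakly unobstructed branes of potential value $\lambda$.

\begin{thm}[Theorems \ref{thm:ff} and \ref{thm:rep}]\label{thm:main}
Let $(M,\omega)$ be a closed symplectic manifold, and let $r_0>0$. There is a finite union $\bL$ of Lagrangian tori in $M$ such that the following hold for every $\lambda\in T^{r_0}\Lambda_0$.
\begin{enumerate}
\item The mirror functor $\cF:\Fuk_\lambda(M)\to\MF(\cA_\bL,\lambda-W)$ is cohomologically fully faithful.
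\item For every matrix factorization $P$ there is a finite rank deformation of $\bL$ with
$\cF(\bL\otimes V,b)\cong P\oplus P[1]$.
\end{enumerate}
Consequently $\cF$ induces an equivalence
$$D^\pi\Fuk_\lambda(M)\simeq D^\pi\MF(\cA_\bL,\lambda-W),$$
and every brane $K$ of potential value $\lambda$ satisfies $K\oplus K[1]\cong(\bL\otimes V,b)$ for some $V$ and $b$.
\end{thm}

No condition is imposed on $[\omega]$ or $c_1(M)$, and no fibration, divisor or generating collection is assumed. The Lagrangian $\bL$ is chosen before the branes. By taking $r_0$ small, it serves for any prescribed finite set of values of $\lambda$, including $0$.

The rank of $V$ is at most a constant times the rank of $P$. This gives a boundedness theorem for the moduli of Lagrangians.

\begin{thm}[Propositions \ref{prop:bounded} and \ref{prop:rigid}]\label{thm:vol}
Fix $\lambda\in\Lambda_+$ and $v>0$. There is one family of objects over an affinoid space which contains $K\oplus K[1]$ for every brane $K$ of potential value $\lambda$ and volume at most $v$. Up to isomorphism, only finitely many of these branes satisfy $HF^{odd}(K,K)=0$.
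\end{thm}

The proof has two parts. The first takes place modulo a small power $T^r$, where the tori bound no discs. We construct a Hochschild cycle whose image under the open-closed map is $T^a$ times the unit, with $a=r/6$. It follows that each object is a retract of a finite twisted complex of tori, up to the factor $T^a$ and modulo $T^r$. That deduction is the generation argument of Abouzaid \cite{Ab}, in the bimodule form of Ganatra \cite{Ga} and the cyclic setting of \cite{AFOOO}. A filtered version of it was introduced by Ambrosioni, Biran and Cornea \cite{ABC}.

Such a twisted complex is still obstructed, so it is not an object of the Fukaya category. The second part turns the approximate retraction into an exact solution of \eqref{eqn:mc} of only twice the rank. The main step is Proposition \ref{prop:double}. It starts from a known way of removing curvature by doubling (see \cite{LV,LL}), which by itself produces only objects that vanish over $\Lambda$. The appearance of $P\oplus P[1]$ is familiar from Thomason-Trobaugh \cite{TT}.

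Our geometric input is the Floer theory of \cite{AFOOO}, used at chain level as stated in Theorem \ref{thm:input} and Remark \ref{rmk:input}. The mirror we obtain is noncommutative and has many generators. We do not claim that it has a commutative model, or that the categories in Theorem \ref{thm:main} are nonzero.

\begin{center}{\bf Notations}\end{center}

We write $\Lambda$ for the Novikov field over $\C$, $\Lambda_0$ for its valuation ring and $\Lambda_+$ for the maximal ideal. Once $r>0$ is fixed, $R=\Lambda_0/T^r\Lambda_0$. All complexes are $\Z/2$-graded, and $\pm$ denotes a Koszul sign. The manifold $M$ is connected of dimension $2n\geq2$. We fix a compatible almost complex structure $J$, and $B(x,s)$ is the open ball for the associated metric.

\section{Maurer-Cartan dga of an obstructed Lagrangian}

We first list the properties of Floer theory that will be used, and then recall the mirror functor.

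\subsection{Floer theory modulo $T^r$}

Let $\bL=\bigcup L_i$ be a finite union of spin Lagrangian tori. A \emph{brane} is a closed relatively spin Lagrangian, possibly with transverse double points, with a flat line bundle and a weak bounding cochain. Fix finitely many branes of potential value $\lambda$. All the Lagrangians are assumed to be in general position.

By \cite[Theorem 1.1, Remark 1.2]{AFOOO}, the tori and the branes are the objects of a curved $A_\infty$-category over $\Lambda_0$. It is strictly unital, its morphism spaces are free of finite rank, and it is cyclic with respect to a perfect pairing $\langle\ ,\ \rangle$. We have $CF(L_i,L_i)=H^*(L_i;\Lambda_0)$ and $m_1\equiv0$ modulo $\Lambda_+$. A power $T^E$ occurs in an operation among the tori only if there is a tree of holomorphic polygons of total area $E$ with the prescribed boundary conditions and corners. We subtract $\lambda\cdot\one$ from every $m_0$, which preserves the $A_\infty$-relations.

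Suppose that $r,\rho>0$ satisfy the following condition.
\begin{equation}\label{eqn:small}
\parbox{0.85\textwidth}{$\lambda\in T^r\Lambda_0$; no $L_i$ bounds a nonconstant stable disc of area less than $r$; and a connected bordered $J$-curve of area less than $r$ lies in the open $\rho$-neighborhood of its boundary.}
\end{equation}
Reduction modulo $T^r$ then gives an uncurved cyclic $A_\infty$-category $\cC$ over $R$. Let $\cB\subset\cC$ be the full subcategory on the tori.

The Hochschild complex $CC_*(\cC)$ is spanned by cyclically composable words $u_0\otimes\cdots\otimes u_k$. We call $k$ the length, and write $\partial$ for the differential. Let $\tau_0:CC_*(\cC)\to R$ be $\langle u_0,\one\rangle$ in length zero, and zero in positive length. For $\alpha=u_0\otimes\cdots\otimes u_k$ and $\beta=w_0\otimes\cdots\otimes w_l$, the trace pairing (see \cite{Shk,Sh}) is
\begin{equation}\label{eqn:Z}
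\begin{split}
Z(\alpha,\beta)=\sum_{i\leq j,\ p\leq q}\pm\str\big(y\mapsto m(u_{i+1},\dots,u_j,\,
&m(u_{j+1},\dots,u_0,\dots,u_i,y,w_{p+1},\dots,w_q),\\
&w_{q+1},\dots,w_0,\dots,w_p)\big).
\end{split}
\end{equation}

\begin{thm}[\cite{AFOOO}]\label{thm:input}
There is an $R$-linear chain map $\fp:CC_*(\cC)\to\Omega^*(M)\otimes R$, the open-closed map, with the following properties.
\begin{enumerate}
\item The form $\fp(\alpha)$ is supported in the open $\rho$-neighborhood of the Lagrangians occurring in $\alpha$.
\item (Duality.) The functional $\tau:=\int_M\fp$ is chain homotopic to $\tau_0$.
\item (Cardy relation.) There is a bilinear map $h$ such that
$$\int_M\fp(\alpha)\wedge\fp(\beta)=\pm Z(\alpha,\beta)+h(\partial\alpha,\beta)\pm h(\alpha,\partial\beta).$$
It vanishes on a pair of words whose Lagrangians are more than $2\rho$ apart.
\end{enumerate}
\end{thm}

\begin{remark}\label{rmk:input}
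The main theorems of \cite{AFOOO} are stated on homology and for unobstructed objects. Parts (2) and (3) are the chain level identities underlying them, namely Stokes' formula on moduli spaces of discs and of annuli. We use them only in area less than $r$, where none of our objects is obstructed. The support statements follow from \eqref{eqn:small}, since each term is defined by a small perturbation of a moduli space of connected curves of area less than $r$. We take Theorem \ref{thm:input} in this form as our starting point, and do not repeat the construction of the perturbations.
\end{remark}

\subsection{The mirror functor}

Choose a basis of $CF(\bL,\bL)$ consisting of the units $\one_{L_i}$ and elements $X_j$. Let $x_j$ be the dual variables, viewed as arrows of a quiver with one vertex for each torus. Let $\cA^\circ$ be the algebra of formal series of paths with coefficients in $\Lambda_0$. Then $\cA_\bL=\cA^\circ\otimes_{\Lambda_0}\Lambda$ is the algebra of series with bounded coefficients, as in \cite{Ho}. For $\tilde b=\sum x_jX_j$, the expansion of the left hand side of \eqref{eqn:mc},
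$$\sum_km_k(\tilde b,\dots,\tilde b)=W\cdot\one+\sum_j\pm\,d(x_j)X_j,$$
defines the curvature $W$ and the derivation $d$ \cite[Chapter 9]{CHL}.

\begin{defn}
A \emph{pre-factorization} consists of graded free $\Lambda_0$-modules $P(L_i)$ of finite rank, and an odd operator $D$ on $\cA^\circ\otimes P$ which satisfies the Leibniz rule. The tensor product is over the idempotents. Its curvature is the $\cA^\circ$-linear map $\Theta=D^2-(\lambda-W)$, which commutes with $D$. It is a \emph{matrix factorization} if $\Theta=0$.
\end{defn}

Morphisms are $\cA^\circ$-linear maps, with differential $[D,-]$. The dg category $\MF(\cA_\bL,\lambda-W)$ has the matrix factorizations as objects, and these morphism complexes tensored with $\Lambda$. We say that two objects are isomorphic \emph{over $\Lambda$} if they are isomorphic in its homotopy category.

The Taylor coefficients of $D$ are operations $\mathfrak n(u_1,\dots,u_k,y)$ with $y\in P$. Thus a matrix factorization is a strictly unital $A_\infty$-module of finite rank over $CF(\bL,\bL)$, and morphisms are normalized pre-morphisms of modules. Modulo $T^r$ we get ordinary modules over $\cB$. For these, the normalized and unnormalized morphism complexes are homotopy equivalent. The mirror functor of \cite{CHL} is the Yoneda functor
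$$\cF(K)=\cA^\circ\otimes CF(\bL,K),\qquad \mathfrak n(u_1,\dots,u_k,y)=m_{k+1}(u_1,\dots,u_k,y).$$

A \emph{twisted object} is a pair $X=(\bL\otimes V,\delta)$, where the odd matrix $\delta$ has coefficients in $\Lambda_0$ and is strictly triangular modulo $\Lambda_+$. We do not require it to solve \eqref{eqn:mc}. Inserting $\delta$ into the operations gives convergent sums. So the category, its modules and the functor $\cF$ all extend to twisted objects, and $\cF(X)$ is a pre-factorization.

\section{Homological algebra modulo $T^r$}

This section is algebraic. We prove two properties of the pairing $Z$, and then show how to remove the curvature from an approximate retraction.

\subsection{Torsion complexes}

\begin{lemma}\label{lem:tors}
Let $C$ be a torsion-free, $T$-adically complete complex over $\Lambda_0$.
\begin{enumerate}
\item If $0\leq c<t$ and $T^c$ kills $H(C/T^tC)$, then $T^c$ kills $H(C)$.
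\item Suppose that $T^s$ kills $H(C)$. Then a cocycle in $T^sC$ is exact. If $dx\in T^tC$ with $t\geq s$, then $x$ is congruent modulo $T^{t-s}$ to a cocycle.
\end{enumerate}
\end{lemma}

\begin{proof}
For a cocycle $x_0$, write successively $T^cx_k=dy_k+T^tx_{k+1}$. Each $x_k$ is closed because $C$ is torsion-free, and $T^cx_0=d\sum_kT^{k(t-c)}y_k$. This proves (1). In (2), a cocycle in $T^sC$ is $T^s$ times a cocycle. If $dx=T^ty$, then $T^sy=dz$ for some $z$, and $x-T^{t-s}z$ is closed.
\end{proof}

\subsection{The trace pairing}

Write $\Delta$ for the diagonal bimodule. For bimodules $\mathcal P$, the multiplication maps $\mathcal P\otimes\Delta\to\mathcal P$ and $\Delta\otimes\mathcal P\to\mathcal P$ are homotopy equivalences, natural up to homotopy. By the cyclic pairing, functionals on Hochschild chains are the same as Hochschild cochains, and $\tau_0$ corresponds to the unit.

\begin{lemma}\label{lem:cap}
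Let $\cB'\subset\cB$ be a full subcategory and $S$ a graded $R$-module. Let $\phi:CC_*(\cB')\to S$ be a homogeneous $R$-linear map which vanishes on boundaries. There is a chain map $\eta:CC_*(\cB')\to CC_*(\cB')\otimes S$ such that
\begin{enumerate}
\item $\eta(\beta)$ involves only objects which occur in $\beta$;
\item $\tau_0\circ\eta=\phi$;
\item if $\beta$ is a cycle, and the tori in $\partial\alpha$ are disjoint from those in $\beta$, then $Z(\eta\alpha,\beta)=\pm Z(\alpha,\eta\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\phi^\sharp$ be the Hochschild cocycle corresponding to $\phi$. It defines a closed bimodule map $\hat\eta:\Delta\to\Delta\otimes S$ by
$$\hat\eta(\dots,y,\dots)=\sum\pm\, m(\dots,y,\dots,\phi^\sharp(\dots),\dots).$$
Let $\eta$ be the induced map on Hochschild chains, that is, the cap product with $\phi^\sharp$. Then (1) is clear. Cyclicity and unitality give $\langle m_j(\dots),\one\rangle=0$ for $j>2$. Hence only the term $m_2(u_0,\phi^\sharp(u_1,\dots,u_k))$ contributes to $\tau_0\eta$, which gives (2).

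For (3), consider any pre-morphism of bimodules $f:\mathcal P\otimes\Delta\otimes\mathcal Q\to\Delta\otimes S$. For Hochschild chains with $u_0\in\mathcal P$ and $w_0\in\mathcal Q$, put
$$Z_f(\alpha,\beta)=\sum_{i,p}\pm\str\big(y\mapsto f(u_{i+1},\dots,u_0,\dots,u_i,y,w_{p+1},\dots,w_0,\dots,w_p)\big).$$
In $Z_{df}$, the terms where an operation is applied after $f$ cancel, by cyclicity of the supertrace, those where an operation containing $y$ is applied before $f$. The remaining terms give
\begin{equation}\label{eqn:Zf}
Z_{df}(\alpha,\beta)=\pm Z_f(\partial\alpha,\beta)\pm Z_f(\alpha,\partial\beta).
\end{equation}
The construction is natural in $\mathcal P$ and $\mathcal Q$. Also $Z=Z_\nu$, where $\nu:\Delta\otimes\Delta\otimes\Delta\to\Delta$ is the iterated multiplication. By naturality of the multiplication maps, both $\nu(\hat\eta\otimes1\otimes1)$ and $\nu(1\otimes1\otimes\hat\eta)$ are homotopic to $\hat\eta\nu$. Write their difference as $df$ and apply \eqref{eqn:Zf}. The second term on the right vanishes as $\partial\beta=0$. The first is a sum of traces on Floer complexes of disjoint tori, so it vanishes too.
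\end{proof}

For a $\cB$-module $P$ of finite rank, the truncated bar complex
\begin{equation}\label{eqn:bar}
C_\ell(P)=\bigoplus_{k=0}^\ell\ \bigoplus_{i_0,\dots,i_k}L_{i_0}\otimes CF(L_{i_0},L_{i_1})[1]\otimes\cdots\otimes CF(L_{i_{k-1}},L_{i_k})[1]\otimes P(L_{i_k})
\end{equation}
is a twisted complex over $\cB$ \cite[Appendix A]{Ab}. Its Yoneda module is the part $\Delta\otimes^{\leq\ell}P$ of $\Delta\otimes_\cB P$ of length at most $\ell$.

\begin{lemma}\label{lem:factor}
Let $\alpha\in CC_*(\cB)$ be a cycle of length at most $\ell$. Suppose that $Z(\alpha,-)$ is chain homotopic to $\pm T^a\tau_0$ on $CC_*(\cC)$. Then, up to homotopy,
\begin{enumerate}
\item $T^a\one_K$ factors through $C_\ell(\cF K)$ for every object $K$ of $\cC$;
\item $T^a\mathrm{id}_P$ factors through $\cF(C_\ell(P))$ for every $\cB$-module $P$ of finite rank.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the $\cC$-bimodule $\mathcal R(K',K)=\hom(K',C_\ell(\cF K))$, and let $\mu:\mathcal R\to\Delta$ be the multiplication. Define a Hochschild cochain of $\cC$ with values in $\mathcal R$, linearly in $\alpha=u_0\otimes\cdots\otimes u_k$, by
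$$\kappa_\alpha(w_1,\dots,w_l)=\sum_{i\leq j}\sum_y\pm\, y^\vee\otimes u_{i+1}\otimes\cdots\otimes u_j\otimes m(u_{j+1},\dots,u_0,\dots,u_i,y,w_1,\dots,w_l).$$
Here $y$ runs over a basis of the relevant morphism space, and $y^\vee$ over the dual basis.

To compute its differential, use the $A_\infty$-relation for the inputs of the last factor. Inner operations containing both $u_0$ and $y$ give the right action on $\mathcal R$. Those containing $y$ but not $u_0$ give the left action, after they are moved to $y^\vee$ by cyclicity. Those among the $w$'s are the usual terms of the Hochschild coboundary. Those among the $u$'s, together with the operations among $u_{i+1},\dots,u_j$, give $\kappa_{\partial\alpha}$. Hence $d\kappa_\alpha=\pm\kappa_{\partial\alpha}=0$.

One more use of cyclicity turns $\langle\mu_*\kappa_\alpha(w_1,\dots,w_l),w_0\rangle$ into \eqref{eqn:Z}. The hypothesis therefore says that $\mu_*\kappa_\alpha$ is cohomologous to $\pm T^a$ times the unit. The component of length zero at $K$ is assertion (1).

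Now restrict to $\cB$, and pass from Hochschild cocycles to bimodule maps. We find that $T^a\mathrm{id}_\Delta$ factors through $\mathcal R$ up to homotopy. Tensor with $P$. Since $\Delta\otimes_\cB P\simeq P$ and
$$\mathcal R\otimes_\cB P=\Delta\otimes^{\leq\ell}(\Delta\otimes_\cB P)\simeq\Delta\otimes^{\leq\ell}P,$$
we obtain (2).
\end{proof}

\subsection{Doubling an approximate retraction}

\begin{prop}\label{prop:double}
Let $r=6a$. Let $P$ be a matrix factorization, and $N$ a pre-factorization whose curvature $\Theta$ is divisible by $T^r$. Suppose that, modulo $T^r$, there are closed morphisms $i:P\to N$ and $p:N\to P$ with $pi$ homotopic to $T^a\mathrm{id}_P$. Then there is a matrix factorization $E$ such that
$$E\simeq N\oplus N[1]\ \text{ modulo }T^a,\qquad E\cong P\oplus P[1]\ \text{ over }\Lambda.$$
\end{prop}

\begin{proof}
Lift $i$, $p$ and the homotopy to $\Lambda_0$, and put $s=2a$. Define
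$$Q=N\oplus N[1],\qquad D_Q=\begin{pmatrix}D&T^s\\-T^{-s}\Theta&-D\end{pmatrix}.$$
Since $\Theta$ commutes with $D$, this is a matrix factorization. The matrix $\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$ is a null-homotopy of $T^s\mathrm{id}_Q$. The same construction applied to $P$ gives $P_s=\Cone(T^s:P\to P)$. We write $\iota$ for the inclusion of the first summand in either case.

The maps $\iota i:P\to Q$ and $p\oplus p:Q\to P_s$ are closed modulo $T^{r-s}$. By Lemma \ref{lem:tors}(2) they are congruent, modulo $T^{r-2s}=T^s$, to closed morphisms $j$ and $q$. The cocycle $qj-T^a\iota$ is exact modulo $T^s$, so it is exact by the same lemma. Hence there is a closed morphism
$$u:E_1:=\Cone(j)\longrightarrow E_2:=\Cone(T^a\iota:P\to P_s)$$
with $\pi'u=\pi$, where $\pi:E_1\to P[1]$ and $\pi':E_2\to P[1]$ are the projections of the two cones.

The factorization $E_2$ consists of $P$ and two copies of $P[1]$, attached by $T^a$ and by $T^s$. The first copy is the target of $\pi'$. The projection $\pi''$ to the second copy is also closed. The differential of the projection $E_2\to P$ is $\pm(T^a\pi'+T^s\pi'')$. Therefore the closed morphism
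$$f=\pi+T^{a}\pi''u:E_1\to P[1]$$
has the property that $T^af$ is exact. So $f$ vanishes over $\Lambda$, although $f\equiv\pi$ modulo $T^a$.

Put $E=\Cone(f)[-1]$. Modulo $T^a$ it equals $\Cone(\pi)[-1]$, which is homotopy equivalent to $Q\equiv N\oplus N[1]$. Over $\Lambda$ it is $E_1\oplus P$, and $E_1\cong P[1]$ because $Q\cong0$.
\end{proof}

\section{Small tori and the fundamental class}

We now choose $\bL$ and construct the cycle required by Lemma \ref{lem:factor}. The translates of one torus give such a cycle locally. These local chains are then used to kill the obstructions to a global one.

\subsection{Choice of $\bL$}\label{subsec:choice}

Choose finitely many Darboux balls and a closed cube in each, so that the interiors of the cubes cover $M$. Take $s_*>0$, smaller than the injectivity radius, such that every metric ball of radius $2s_*$ lies in a cube. We make the following choices in order.
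\begin{itemize}
\item A number $\rho>0$ with $30n^2\rho<s_*$, such that the $3\rho$-neighborhood of each cube lies in its chart.
\item A number $A>0$ such that, for each $v$ within $\rho$ of a cube, the torus
$$L_v=\{z\in\C^n:\pi|z_k-v_k|^2=A\text{ for all }k\}$$
in that chart lies in $B(v,\rho)$. The tori in one chart carry orientations and spin structures related by translation.
\item A number $0<r\leq\min(r_0,A/2)$ for which the last clause of \eqref{eqn:small} holds. It exists by the monotonicity lemma. Put $a=r/6$ and $e=a/2n$.
\item A linear triangulation $\Sigma_i$ of each cube. The simplices have diameter less than $\rho$, and are as small as Proposition \ref{prop:family} requires.
\end{itemize}
Let $\bL$ be the union of the $L_v$ over all vertices of all $\Sigma_i$. We move the vertices slightly so that the tori are in general position.

A stable disc on $L_v$ of area less than $r$ lies in the chart. Its area is then a multiple of $A$, so it is constant. Thus \eqref{eqn:small} holds. The point class $g_v\in H^n(L_v)$ is a cycle in $CC_*(\cB)$, and $\tau(g_v)=1$.

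\subsection{Translates of a torus}

Let $\varepsilon$ be the augmentation of a simplicial chain complex. It is $1$ on vertices and $0$ on the other simplices.

\begin{prop}\label{prop:family}
If the simplices of $\Sigma_i$ are small enough, there is a chain map
$$\alpha_i:C_*(\Sigma_i)\to CC_*(\cB)$$
such that $\alpha_i(\sigma)$ involves only the tori at the vertices of $\sigma$, and $\tau\alpha_i=T^e\varepsilon$.
\end{prop}

\begin{proof}
\emph{Step 1: removing the areas.} Fix a simplex $\sigma$ and put the origin at one of its vertices. The form $\frac12\omega(z,dz)$ has a primitive $f_0:L_0\to\R/A\Z$. It has the primitive $f_v(z)=f_0(z-v)+\frac12\omega(v,z)$ on $L_v$. Give a generator $X$ at $z\in L_v\cap L_{v'}$ the action $\fa(X)=\pm(f_v(z)-f_{v'}(z))$, and give $H^*(L_v)$ action zero. The sign is chosen so that, by Stokes' formula, a polygon in the chart with inputs $X_1,\dots,X_k$ and output $X_0$ has area
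\begin{equation}\label{eqn:area}
E\equiv\fa(X_0)-\fa(X_1)-\cdots-\fa(X_k)\pmod A.
\end{equation}

The actions tend to zero with the diameter of $\sigma$. So we may assume that they have real representatives of absolute value at most $e/(2n+2)$. For $k\leq2n+1$ and $E<r$, the congruence \eqref{eqn:area} is then an equality, because $e<r\leq A/2$. Hence each structure constant of $\cB$ among the tori of $\sigma$, with at most $2n+1$ inputs, is a complex number times $T^E$ for this value $E\leq e$. These complex numbers define operations over $\C$ which satisfy the $A_\infty$-relations with at most $2n+1$ inputs. Call this structure $\cT_\sigma$. For a face $\sigma'\subset\sigma$, the structure $\cT_{\sigma'}$ is the restriction of $\cT_\sigma$.

The areas of the polygons counted by $\cT_\sigma$ also tend to zero with the diameter. By monotonicity, we may assume that these polygons lie in a Weinstein neighborhood of $L_0$. There the tori of $\sigma$ are exact graphs, and no bubbling occurs. By the Hamiltonian invariance of exact Floer theory \cite{Se}, all objects of the cohomology category $H\cT_\sigma$ are isomorphic.

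\emph{Step 2: a chain map over $\C$.} For $j\leq0$, let $G_j$ be the space of simplicial cochains $\gamma$ such that each $\gamma(\sigma)$ is a Hochschild chain of $\cT_\sigma$ of length at most $j+\dim\sigma$. It is a complex under
$$(\mathsf D\gamma)(\sigma)=\partial\gamma(\sigma)\pm\gamma(\partial\sigma).$$
Only words with at most $2n+1$ letters occur, and $G_j=0$ for $j<-2n$. Fix a vertex $v_0$, and let $G_j'\subset G_j$ consist of the cochains which vanish at $v_0$.

The differential of $G_j/G_{j-1}$ is induced by $m_1$. Hence
$$H(G_j/G_{j-1})=\prod_\sigma CC_{j+\dim\sigma}(H\cT_\sigma),$$
where the subscript denotes length. With the connecting maps, these groups are the terms in degrees $j\leq0$ of a total complex: that of simplicial cochains with values in the ordinary Hochschild complexes of the $H\cT_\sigma$. By Step 1, face inclusions induce equivalences of these categories. So their Hochschild homologies form a local system on $\Sigma_i$. Since $\Sigma_i$ is contractible, restriction to $v_0$ is a quasi-isomorphism from the total complex. It is surjective, so its kernel is acyclic. This says that
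$$H(G'_{j+1}/G'_j)\to H(G'_j/G'_{j-1})\to H(G'_{j-1}/G'_{j-2})$$
is exact for $j\leq-1$. By increasing induction on $j\leq-1$, every cycle of $G'_j$ bounds in $G'_{j+1}$.

Let $\tilde g\in G_0$ be $g_{v_0}$ at $v_0$ and zero elsewhere. Then $\mathsf D\tilde g$ is a cycle of $G'_{-1}$, so it equals $\mathsf Dy$ for some $y\in G_0'$. Thus $\gamma=\tilde g-y$ is a chain map with $\gamma(v_0)=g_{v_0}$.

\emph{Step 3: restoring the areas.} For a cyclic word $w$, let $\fa(w)$ be the sum of the actions of its letters. It is independent of the primitives, and hence of $\sigma$. For the words in $\gamma$ we have $|\fa(w)|\leq e$. By Step 1, the substitution $w\mapsto T^{e+\fa(w)}w$ turns $\gamma$ into a chain map $\alpha_i$ with values in $CC_*(\cB)$.

The simplicial cocycle $\tau\alpha_i-T^e\varepsilon$ vanishes at $v_0$. Hence it equals $c\circ\partial$ for some cochain $c$. Put $H(\sigma)=c(\sigma)g_v$, where $v$ is a vertex of $\sigma$. Replacing $\alpha_i$ by $\alpha_i-H\partial$ gives $\tau\alpha_i=T^e\varepsilon$.
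\end{proof}

\subsection{Local vanishing of Hochschild homology}

We can compute $\fp\alpha_i$ from its support alone. Regard forms as currents, with signs normalized so that $\fp$ commutes with the boundary. Write $[\sigma]$ for the current of integration over a simplex, and choose a point $x_\sigma$ in each simplex.

\begin{lemma}\label{lem:carrier}
Let $\Sigma\subset M$ be a smooth simplicial complex with simplices of diameter less than $\rho$. Let $s_0,\dots,s_{2n}\in[\rho,s_*)$ satisfy $s_{k+1}\geq s_k+\rho$, and put $U_\sigma=B(x_\sigma,s_{\dim\sigma})$. Let $\alpha:C_*(\Sigma)\to CC_*(\cB)$ be a chain map with $\tau\alpha=T^t\varepsilon$, such that $\fp\alpha(\sigma)$ is supported in $U_\sigma$. Then
$$\fp\alpha(\sigma)=T^t[\sigma]+\partial H(\sigma)+H(\partial\sigma)$$
for some currents $H(\sigma)$ supported in $U_\sigma$.
\end{lemma}

\begin{proof}
The compactly supported currents in a ball which vanish on the constant function $1$ form an acyclic complex. The current $\fp\alpha(\sigma)-T^t[\sigma]$ lies in this complex for $U_\sigma$, tensored with $R$. The ball of a face of $\sigma$ is contained in $U_\sigma$. So $H$ can be constructed in these complexes by induction on $\dim\sigma$.
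\end{proof}

Write $\cB(x,s)$ for the full subcategory on the tori contained in $B(x,s)$. Put $\rho'=(2n+6)\rho$.

\begin{prop}\label{prop:local}
Suppose that $s+\rho'<s_*$. Let $\beta\in CC_*(\cB(x,s))$ be a cycle with $\tau(\beta)=0$. Then $T^e\beta$ is a boundary in $CC_*(\cB(x,s+\rho'))$.
\end{prop}

\begin{proof}
Choose $\Sigma_i$ containing $B(x,s_*)$. Let $c$ be the sum of its oriented top simplices which meet $B(x,s+(2n+4)\rho)$, and put $\alpha=\alpha_i(c)$. This is a chain of $\cB':=\cB(x,s+\rho')$. The simplices of $\partial c$ miss $B(x,s+(2n+4)\rho)$. So the tori in $\partial\alpha$ are more than $2\rho$ away from $B(x,s)$.

Apply Lemma \ref{lem:carrier} to $\alpha_i$, with $s_k=(k+3)\rho$. The current $H(\partial c)$ is supported outside $B(x,s+\rho)$, and $[c]$ is the function $1$ on that ball. Hence
\begin{equation}\label{eqn:localunit}
\int_M\fp(\alpha)\wedge\xi=\pm T^e\int_M\xi
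\end{equation}
for every closed form $\xi$ supported in $B(x,s+\rho)$, with coefficients in any $R$-module.

Let $S$ be the quotient of $CC_*(\cB')$ by the boundaries, and $\phi$ the quotient map. Take $\eta$ from Lemma \ref{lem:cap}. Then $\eta\beta$ is a cycle of $\cB(x,s)$ with coefficients in $S$. The tori in $\partial\eta\alpha$ are among those in $\partial\alpha$. Up to signs we have
$$T^e\phi(\beta)=T^e\tau(\eta\beta)=\int_M\fp(\alpha)\wedge\fp(\eta\beta)
=Z(\alpha,\eta\beta)=Z(\eta\alpha,\beta)=\int_M\fp(\eta\alpha)\wedge\fp(\beta).$$
The first equality uses Lemma \ref{lem:cap}(2) and Theorem \ref{thm:input}(2). The second is \eqref{eqn:localunit}, and the fourth is Lemma \ref{lem:cap}(3). The third and fifth are the Cardy relation, whose homotopy terms vanish by the distance condition.

Since $\tau(\beta)=0$, we have $\fp(\beta)=d\zeta$ with $\zeta$ supported in $B(x,s+\rho)$. The form $\fp(\eta\alpha)$ is closed on this ball, by Theorem \ref{thm:input}(1). So the last integral is zero, and $\phi(T^e\beta)=0$.
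\end{proof}

\subsection{The global cycle}

\begin{prop}\label{prop:global}
There is a cycle $\alpha\in CC_*(\cB)$ with $[\fp(\alpha)]=T^a\cdot1$ in $H^*(M;R)$. It satisfies the hypothesis of Lemma \ref{lem:factor} for some $\ell$.
\end{prop}

\begin{proof}
Let $\Sigma$ be a smooth triangulation of $M$ with simplices of diameter less than $\rho$. Put $t_k=2\rho+k(\rho+\rho')$, so that $t_{2n}+\rho<s_*$. We construct chain maps $\alpha^{(k)}$ on the $k$-skeleton with
$$\alpha^{(k)}(\sigma)\in CC_*(\cB(x_\sigma,t_{\dim\sigma})),\qquad\tau\alpha^{(k)}=T^{ke}\varepsilon.$$

For a vertex $x$, let $\alpha^{(0)}(x)=g_v$, where $L_v\subset B(x,2\rho)$. Suppose that $\alpha^{(k)}$ is given, and let $\sigma$ be a $(k+1)$-simplex. Then $\alpha^{(k)}(\partial\sigma)$ is a cycle of $\cB(x_\sigma,t_k+\rho)$ on which $\tau$ vanishes. By Proposition \ref{prop:local}, $T^e\alpha^{(k)}(\partial\sigma)=\partial\gamma$ for a chain $\gamma$ of $\cB(x_\sigma,t_{k+1})$. Put $\alpha^{(k+1)}(\sigma)=\gamma-\tau(\gamma)g_v$, with $L_v\subset B(x_\sigma,2\rho)$. On the $k$-skeleton put $\alpha^{(k+1)}=T^e\alpha^{(k)}$. This completes the induction.

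Let $\alpha$ be the image of the fundamental cycle under $\alpha^{(2n)}$. Lemma \ref{lem:carrier}, with $s_k=t_k+\rho$, gives $[\fp(\alpha)]=T^{2ne}=T^a$. By Theorem \ref{thm:input}(3), the functional $Z(\alpha,-)$ on $CC_*(\cC)$ is chain homotopic to $\pm T^a\tau$. By Theorem \ref{thm:input}(2) it is chain homotopic to $\pm T^a\tau_0$.
\end{proof}

\section{The mirror functor is an equivalence}

We return from $R$ to $\Lambda$ and prove Theorem \ref{thm:main}. Throughout, $\ell$ is the length of the cycle in Proposition \ref{prop:global}.

\subsection{Morphisms}

\begin{thm}\label{thm:ff}
For all objects $K,K'$ of $\Fuk_\lambda(M)$, the map
\begin{equation}\label{eqn:yoneda}
CF(K,K')\to\hom(\cF K,\cF K')
\end{equation}
is a quasi-isomorphism over $\Lambda$.
\end{thm}

\begin{proof}
Both sides are torsion-free and $T$-adically complete over $\Lambda_0$. So Lemma \ref{lem:tors}(1) applies to the cone.

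First let $K$ be a brane, and work modulo $T^r$. On cohomology, the kernel and cokernel of \eqref{eqn:yoneda} are $R$-linear functors of the first argument. When that argument is a torus, the map is a homotopy equivalence by the Yoneda lemma. Filtering by length, we see that both functors vanish on $C_\ell(\cF K)$. By Lemma \ref{lem:factor}(1), their values on $K$ are killed by $T^a$. So $T^{2a}$ kills the cohomology of the cone modulo $T^r$. As $2a<r$, it kills the cohomology of the cone itself.

Now let $K=(\bL\otimes V,b)$. Choose $0<t\leq r$ with $b\equiv0$ modulo $T^t$. Modulo $T^t$ the object $K$ is a sum of shifts of tori, so the cone is acyclic by the Yoneda lemma. Lemma \ref{lem:tors}(1) applies with $c=0$.
\end{proof}

\subsection{Objects}

The next lemma is a form of the homotopy invariance of Maurer-Cartan solutions, as in \cite{ELO}.

\begin{lemma}\label{lem:lift}
Let $E$ be a matrix factorization. Let $X=(\bL\otimes V,\delta)$ be a twisted object which solves \eqref{eqn:mc} modulo $T^a$, and suppose that $\cF(X)\simeq E$ modulo $T^a$. Then there is an exact solution $\delta'\equiv\delta$ modulo $T^a$ with $\cF(\bL\otimes V,\delta')\simeq E$.
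\end{lemma}

\begin{proof}
By the Yoneda lemma, the given equivalence is induced by an element $y\in E(X)$ which is closed modulo $T^a$. We solve \eqref{eqn:mc} for $\delta$ together with
$$\sum\mathfrak n(\delta,\dots,\delta,y)=0.$$
The two equations form the Maurer-Cartan equation of the curved $A_\infty$-algebra $\End(X)\oplus E(X)[-1]$, in which $E(X)$ is a square-zero ideal with zero right action. Modulo $T^a$, its differential twisted by $(\delta,y)$ is that of the cone of $\End(X)\to E(X)$. This map is the value of the given equivalence on $X$. So the twisted complex is acyclic modulo $T^a$.

Suppose that $(\delta,y)$ solves the equation with error $T^to$, where $t\geq a$. The $A_\infty$-relation $m_1(m_0)=0$ shows that $o$ is closed. Hence $o\equiv-m_1(z)$ modulo $T^a$ for some $z$. Adding $T^tz$ to $(\delta,y)$ makes the error divisible by $T^{t+a}$. The process converges to a solution $(\delta',y')$.

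The element $y'$ gives a closed morphism $\cF(\bL\otimes V,\delta')\to E$ whose cone is contractible modulo $T^a$. Lemma \ref{lem:tors}(1), applied to the endomorphisms of the cone with $c=0$, shows that the cone is contractible.
\end{proof}

\begin{thm}\label{thm:rep}
There are constants $C_0,\epsilon_0>0$ with the following property. For every matrix factorization $P$ there is a finite rank deformation $(\bL\otimes V,b)$ with
$$\cF(\bL\otimes V,b)\cong P\oplus P[1]\ \text{ over }\Lambda,\qquad\dim V\leq C_0\rk P,\qquad b\equiv0\ \text{ modulo }T^{\epsilon_0}.$$
\end{thm}

\begin{proof}
Consider the twisted complex $C_\ell(P)$ over $R$. Its twisting matrix lowers the length in \eqref{eqn:bar}, except for a differential $d_0$ on the multiplicity spaces. By the Smith normal form, these spaces have homogeneous bases $\{y_k\}$ and $\{z_k\}$ with $d_0y_k=T^{t_k}z_k$, where $0\leq t_k\leq r$. Let $I$ be the span of the $z_k$ with $t_k<r/2$. Since $d_0^2=0$, the map $d_0$ kills $I$ modulo $T^{r/2}$. It also has image in $I$ modulo $T^{r/2}$. Hence $C_\ell(P)$ has a split filtration with $h_0=2(\ell+1)$ steps, which the twisting matrix strictly lowers modulo $T^{r/2}$.

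Lift $C_\ell(P)$ to a twisted object $Y$ over $\Lambda_0$. The curvature of $N=\cF(Y)$ is divisible by $T^r$. By Lemma \ref{lem:factor}(2), the pair $P,N$ satisfies the hypothesis of Proposition \ref{prop:double}. We get a matrix factorization $E$ with $E\cong P\oplus P[1]$ over $\Lambda$ and $E\simeq\cF(Y\oplus Y[1])$ modulo $T^a$. Lemma \ref{lem:lift} gives an exact solution $\delta'$ on the underlying object $\bL\otimes V$ of $Y\oplus Y[1]$, with $\cF(\bL\otimes V,\delta')\simeq E$. By \eqref{eqn:bar},
$$\dim V\leq2(\ell+1)\big(\rk CF(\bL,\bL)\big)^\ell\rk P.$$

It remains to make the valuation positive. Split the filtration as $V=V^1\oplus\cdots\oplus V^{h_0}$. The block of $\delta'$ from $V^j$ to $V^{j'}$ is divisible by $T^a$ unless $j>j'$. Put $\epsilon_0=a/h_0$, and define $b$ by multiplying this block by $T^{(j-j')\epsilon_0}$. Every block of $b$ is divisible by $T^{\epsilon_0}$. Since $b$ is conjugate to $\delta'$ by a diagonal matrix of scalars, it solves \eqref{eqn:mc} and defines an isomorphic object over $\Lambda$.
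\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assertions (1) and (2) are Theorems \ref{thm:ff} and \ref{thm:rep}. By (2), every matrix factorization is a summand of an object in the image of $\cF$. With (1) this gives the equivalence. For a brane $K$, apply (2) to $P=\cF(K)$. By (1), the resulting isomorphism comes from an isomorphism $K\oplus K[1]\cong(\bL\otimes V,b)$.
\end{proof}

\section{Application: branes of bounded volume}

We finally let the brane vary. Two further standard facts are used here. The filtered $A_\infty$-algebra of $\bL$ is independent of the auxiliary choices up to isomorphism, and Hamiltonian isotopic branes are isomorphic over $\Lambda$ \cite{AJ,Fu}. So for any finite collection of branes we may regard the $\cF(K)$ as matrix factorizations over one fixed model of $\cA_\bL$. We take $C_0$ and $\epsilon_0$ for that model.

Let $\mathcal{MC}_N$ be the space of solutions of \eqref{eqn:mc} with $\dim V\leq N$ and $b\equiv0$ modulo $T^{\epsilon_0}$. It is a disjoint union over finitely many graded dimension vectors. The term of degree $k$ in \eqref{eqn:mc} is divisible by $T^{k\epsilon_0}$ there, so the equations lie in a Tate algebra. Hence $\mathcal{MC}_N$ is an affinoid space \cite{BGR}. It carries a tautological family $\mathcal E$ of objects.

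\begin{prop}\label{prop:bounded}
There is a constant $C_1$ such that every brane $K$ of potential value $\lambda$ satisfies $K\oplus K[1]\cong\mathcal E_x$ for some $x\in\mathcal{MC}_N$, with $N=C_1\vol(K)$.
\end{prop}

\begin{proof}
Choose Hamiltonian diffeomorphisms $\psi_t$, parametrized by a closed ball, such that $t\mapsto\psi_t(z)$ is a submersion for every $z\in M$. Crofton's inequality \cite[Lemma 4.1]{CGGM} gives
$$\int\#(\psi_t(\bL)\cap K)\,dt\leq C\vol(K),$$
with $C$ independent of $K$. So for a set of $t$ of positive measure, $K'=\psi_t^{-1}(K)$ is in general position and $\rk\cF(K')=\#(\bL\cap K')\leq C'\vol(K)$. Apply Theorems \ref{thm:rep} and \ref{thm:ff}.
\end{proof}

Call an object \emph{rigid} if its odd self-Floer cohomology vanishes. A brane on an embedded rational homology sphere of even dimension is an example.

\begin{prop}\label{prop:rigid}
For each $v>0$, there are only finitely many isomorphism classes of rigid branes of potential value $\lambda$ and volume at most $v$.
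\end{prop}

\begin{proof}
By the Krull-Schmidt theorem, $K\oplus K[1]$ has finitely many summands up to isomorphism. By Proposition \ref{prop:bounded}, it suffices to show that the points $x\in\mathcal{MC}_N$ with $\cF\mathcal E_x\cong P\oplus P[1]$ and $P$ rigid give finitely many isomorphism classes.

Let $x$ be such a point, and put $k=\dim HF(\mathcal E_x,\mathcal E_x)$. Let $Y_k$ be the reduced Zariski closed subspace where this dimension is at least $k$. We claim that $\mathcal E_y\cong\mathcal E_x$ for all $y$ in a Zariski neighborhood of $x$ in $Y_k$. Since $k$ is bounded and each $Y_k$ is Noetherian, the claim proves the proposition.

Let $H$ be a strictly unital minimal model of $\End(P)$. It is purely even, and $H\otimes\End(\Lambda^{1|1})$ is a minimal model of $\End(\mathcal E_x)$. Let $\mathcal O$ be the completed local ring of $Y_k$ at $x$, which is reduced. By homological perturbation, the family over $\mathcal O$ is given by a Maurer-Cartan element $c$ of this minimal model, with coefficients in the maximal ideal. The differential $m_1^c$ acts on a free module of rank $k$. Its cohomology has rank at least $k$ at each generic point of $\mathcal O$, so $m_1^c=0$.

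As $H$ is even, $c$ anticommutes with the parity operator $\varsigma$ of $\Lambda^{1|1}$. Strict unitality gives $m_1^c(\one\otimes\varsigma)=\pm2\varsigma c$. Therefore $c=0$, and the identity of $\mathcal E_x$ extends to a closed morphism $\mathcal E_x\to\mathcal E$ over $\mathcal O$. Completion is flat, so the identity also extends to a closed morphism over a Zariski neighborhood of $x$ in $Y_k$. The endomorphism complex of its cone is free of finite rank and acyclic at $x$. Hence it is acyclic near $x$, which proves the claim.
\end{proof}

\end{document}
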